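\documentclass[reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,amscd,enumerate,hyperref}

\newtheorem{thm2}{Theorem}
\newtheorem{cor2}{Corollary}
\newtheorem{ques2}{Question}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathbb V}
\newcommand{\HH}{\mathrm H}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\fH}{\mathfrak H}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

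\begin{document}

\title[The Hodge and Franchetta conjectures for abelian varieties]{Generic cycles, theta series, and the Hodge and Franchetta conjectures for abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $g\geq 7$ we construct Hodge classes on powers of the universal abelian variety of dimension $g$ with level structure that vanish on every fiber, but do not vanish over any non-empty Zariski open subset of the moduli space. It follows that the Franchetta property for powers of abelian varieties, the subject of a question of Vial, is incompatible with the Hodge conjecture. It also follows that the Hodge conjecture fails if the Chow rings of the powers of a very general abelian variety of dimension $g$ are generated by divisors. The main ingredient is a criterion for a cohomology class with coefficients to survive at the generic point of a Siegel modular variety. We prove it using characteristic varieties of Hodge modules and the Ax--Schanuel theorem, and we apply it to theta series attached to quaternion division algebras.
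\end{abstract}

\maketitle

\section*{Introduction}

Varieties are defined over $\C$, and cycles have rational coefficients. Let $\mathcal Y\to B$ be a smooth projective family over a smooth connected base, and let $z$ be a cycle on $\mathcal Y$. If $z$ is rationally trivial on a very general fiber, then it is rationally trivial over a non-empty open subset $U\subseteq B$; see \cite[\S 3.1]{voisin}. In particular its cohomology class vanishes over $U$.

The restrictions to a fiber of cycles on $\mathcal Y$ are said to be \emph{generically defined}, and the family has the \emph{Franchetta property} if generically defined cycles inject into the cohomology of the fibers. This property is conjectured for universal families of hyperK\"ahler varieties \cite{flv}. For abelian varieties, let $\mathcal A_{g,d,N}$ be the moduli space of abelian varieties of dimension $g$ with a polarization of degree $d^2$ and a level-$N$ structure. Following Vial \cite{vial}, a cycle on a power $A^k$ of such an abelian variety is called generically defined if it comes from the $k$-fold fiber power of the universal family over $\mathcal A_{g,d,N}$, for some $N\geq3$. Vial proved the generalized Bloch conjecture for generically defined correspondences, and asked what the generically defined cycles are.

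\begin{ques2}[{Vial \cite[Question 2.8]{vial}}]\label{Q}
Is every generically defined cycle on a power of an abelian variety symmetrically distinguished in the sense of O'Sullivan \cite{osullivan}?
\end{ques2}

A positive answer would give the Franchetta property for all powers of the universal abelian variety, and would show that generically defined cycles are polynomials in the polarization and the Poincar\'e class. For divisors, see Fringuelli--Pirisi \cite{fp}.

We show that for every $g\geq7$ a positive answer contradicts the Hodge conjecture. Theorems \ref{T:1}, \ref{T:2} and \ref{T:3} below are unconditional. We do not know whether the Hodge classes we construct are algebraic, so the negative answer to Question \ref{Q} in Corollary \ref{C:1} does depend on the Hodge conjecture.

\subsection{Hodge classes at the generic point}
Our main result is the following.

\begin{thm2}\label{T:1}
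Let $g\geq7$, $d\geq1$ and $k>\binom{g-1}{2}$. Let $N$ be sufficiently divisible, let $B$ be a connected component of $\mathcal A_{g,d,N}$, and let $\cX^k\to B$ be the $k$-fold fiber power of the universal abelian variety. Then any smooth projective compactification of $\cX^k$ carries a rational Hodge class $\alpha$ of degree $2(k+g-1)$ such that
\begin{enumerate}[\rm(i)]
\item $\alpha$ restricts to zero on every fiber of $\cX^k\to B$;
\item $\alpha$ restricts to a non-zero class over every non-empty Zariski open subset of $B$.
\end{enumerate}
\end{thm2}

This should be compared with the work of Bergeron and Li \cite{bl} on hyperK\"ahler varieties, where Hodge classes of low degree that vanish on the fibers are shown to be supported over Noether--Lefschetz loci. The classes of Theorem \ref{T:1} are supported over no proper subvariety, special or not.

\subsection{A non-vanishing criterion}
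Let $B=\Gamma(N)\backslash\fH_g$ be the Siegel modular variety of level $N$, and let $\V$ be the variation of Hodge structure of weight $0$ on $B$ attached to the representation of $\Sp_{2g}$ of highest weight $(k,k,0,\dots,0)$. The class $\alpha$ comes from the lowest weight part of $\HH^{2g-2}(B,\V)$. The additive group $\Sym_g(\Z)$ of integral symmetric matrices acts on this space, through the translations $\tau\mapsto\tau+b$. A rational symmetric matrix $T$ defines a character $\chi_T(b)=e^{2\pi i\tr(Tb)}$ of this group.

\begin{thm2}\label{T:2}
Let $g\geq7$ and $k>\binom{g-1}2$. Assume that
\begin{equation}\label{eq:star}\tag{$*$}
{}^tuTu\notin\Z\quad\text{for every primitive vector } u\in\Z^4\oplus0\subset\Z^g .
\end{equation}
Then every non-zero $\chi_T$-eigenvector in $W_{2g-2}\HH^{2g-2}(B,\V_\C)$ has non-zero restriction to every non-empty Zariski open subset of $B$.
\end{thm2}

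Non-vanishing at a generic point is usually detected by an infinitesimal invariant, that is, by a section of a coherent sheaf. Our classes live instead in $\HH^{g-1}$ of a vector bundle, and that group dies on every affine open set. We use a gap in the Hodge degrees of the de Rham complex of $\V$. The gap implies that removing a divisor $Z$ from $B$ changes the relevant graded piece of the complex only at points where the characteristic variety of $\cO_B(*Z)$ contains a non-zero covector of rank at most $4$ (Proposition \ref{P:gap}). The Ax--Schanuel theorem confines those points, in codimension at most $g-1$, to loci of abelian varieties that contain an elliptic curve (Proposition \ref{P:conormal}). Condition \eqref{eq:star} then excludes these loci.

The study of cycles through graded de Rham complexes goes back to Griffiths, Green, Voisin and Nori \cite{nori}; for generic abelian varieties see Fakhruddin \cite{fakhruddin}. The Ax--Schanuel theorem was used to obtain transversality, for the Betti map, by Andr\'e, Corvaja and Zannier \cite{acz}.

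The eigenvectors required by Theorem \ref{T:2} are constructed in Section \ref{S:theta}, as theta lifts from the orthogonal group of an indefinite quaternion division algebra. That construction is an instance of the stable range lifting of Howe \cite{howe1} and Li \cite{li1,li2}; we give the argument in the case we need. Hodge classes not spanned by special cycles were found on Hilbert modular surfaces by Harder, Langlands and Rapoport \cite{hlr}. For the special cycles of degree $2g-2$ on Siegel modular varieties, see \cite{gl,ggi}.

\subsection{Applications}
Section \ref{S:app} draws the consequences for algebraic cycles.

\begin{thm2}\label{T:3}
The class $\alpha$ of Theorem \ref{T:1} can be chosen with the following property. If $z$ is a cycle on $\cX^k$ with class $\alpha|_{\cX^k}$, then the restriction of $z$ to a very general fiber is not a polynomial in divisors. In particular it is non-zero.
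\end{thm2}

\begin{cor2}\label{C:1}
Let $A$ be a very general polarized abelian variety of dimension $g\geq7$, and let $k>\binom{g-1}2$. Assume the Hodge conjecture for the varieties of Theorem \ref{T:1}. Then:
\begin{enumerate}[\rm(1)]
\item The homologically trivial generically defined cycles span an infinite-dimensional subspace of $\CH^{k+g-1}(A^k)$. In particular, the answer to Question \ref{Q} is negative.
\item The ring $\CH^*(A^k)$ is not generated by divisors.
\end{enumerate}
\end{cor2}

In dimension at most $5$, cycles on very general abelian varieties that are not polynomials in divisors have been obtained from Jacobians and Prym varieties \cite{nori2,fakhruddin}. Those constructions are unavailable in large dimension. Corollary \ref{C:1} says that the Hodge conjecture requires such cycles on powers of $A$ for every $g\geq7$, and requires them to be defined over the function field of a Siegel modular variety.

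\section{Preliminaries}

We fix once and for all
$$g\geq7,\qquad n:=g-1,\qquad \delta:=\tfrac12g(g+1),\qquad k>\tbinom{g-1}{2}.$$

\subsection{Siegel modular varieties}
Until Section \ref{S:app}, $B=\Gamma(N)\backslash\fH_g$, where $\Gamma(N)\subset\Sp_{2g}(\Z)$ is the principal congruence subgroup of level $N\geq3$. It is smooth of dimension $\delta$. Let $f:\cX\to B$ be the universal abelian variety and $E$ its Hodge bundle. For $\nu=(\nu_1\geq\dots\geq\nu_g)$, we write $E_\nu$ for the bundle attached to $E$ and to the representation of $\mathrm{GL}_g$ of highest weight $\nu$. The Kodaira--Spencer map identifies $\Omega^1_B$ with $\Sym^2E$. Thus a covector $\tr(\xi\,d\tau)$ has a \emph{rank}, namely the rank of the symmetric matrix $\xi$.

Let $V$ be the irreducible $\Q$-representation of $\Sp_{2g}$ of highest weight $\lambda=(k,k,0,\dots,0)$. It is a summand of $(\bigwedge^2\Q^{2g})^{\otimes k}$. We normalize the associated variation of Hodge structure $\V$ to have weight $0$, so that $\V(-k)$ is a direct summand of $R^{2k}f^k_*\Q$. The corresponding filtered flat bundle is denoted $\cV$. The group $\Sp_{2g}(\Z)$ acts on all these objects.

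\begin{defn}
For a symplectic plane $P\subset\Q^{2g}$, let $\fH_P\cong\fH_1\times\fH_{g-1}$ be the set of points of $\fH_g$ at which $P$ is a Hodge sub-structure. Its image in $B$ is a closed subvariety of codimension $n$, which we call a \emph{product locus}.
\end{defn}

\subsection{The graded de Rham complex}
Let $\bar B$ be a smooth projective toroidal compactification of $B$ with normal crossing boundary. We use the same symbol for an automorphic bundle and for its canonical extension. The graded pieces of the logarithmic de Rham complex of $\cV$ are given by Kostant's theorem; see \cite{kostant} and \cite[Ch.~VI, \S5]{fc}. For a subset $I\subseteq\{1,\dots,g\}$, put
$$\ell(I)=\sum_{i\in I}i,\qquad p(I)=\ell(I)+k\bigl(\#(I\cap\{g-1,g\})-1\bigr).$$
Then
\begin{equation}\label{eq:bgg}
\gr_F^p\DR(\cV)\simeq\bigoplus_{p(I)=p}E_{\nu(I)}[-\ell(I)],\qquad
\gr^p_F\HH^s(B,\V_\C)=\bigoplus_{p(I)=p}\HH^{s-\ell(I)}(\bar B,E_{\nu(I)}).
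\end{equation}
To obtain $\nu(I)$, list the entries $1,\dots,g-2,k+g-1,k+g$ of $\lambda+\rho$, change the sign of the $i$-th one for each $i\notin I$, arrange the result in decreasing order, and add $(1,2,\dots,g)$.

Our assumption on $k$ produces the following gap:
\begin{equation}\label{eq:gap}
p(I)<0\ \text{ if } I\subseteq\{1,\dots,g-2\},\qquad p(I)\geq n\ \text{ otherwise}.
\end{equation}
Moreover $p(I)=n$ only for $I=\{g-1\}$. Hence
$$\gr^n_F\DR(\cV)\simeq\cE[-n],\qquad\text{where }\cE:=E_{(k+g,1,\dots,1,-k)}.$$

\begin{lem}\label{L:hodge}
The Hodge structure $W_{2n}\HH^{2n}(B,\V)$ is purely of type $(n,n)$, and the natural $\Sp_{2g}(\Z)$-equivariant map
$$r:W_{2n}\HH^{2n}(B,\V_\C)\longrightarrow\gr_F^n\HH^{2n}(B,\V_\C)=\HH^n(\bar B,\cE)\longrightarrow\HH^n(B,\cE)$$
is injective.
\end{lem}
\begin{proof}
As $B$ is smooth, this Hodge structure is pure of weight $2n$. Suppose it has a non-zero component of type $(p,q)$. By \eqref{eq:bgg}, $p=p(I)$ for some $I$ with $\ell(I)\leq2n$. Such an $I$ does not contain both $g-1$ and $g$, so $p\leq\ell(I)\leq2n$. By Hodge symmetry the same holds for $q$. Since $p+q=2n$, both are non-negative, and \eqref{eq:gap} gives $p=q=n$.

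It follows that the first arrow is injective. The second is injective by Lan's higher Koecher principle \cite[Thm.~2.5]{lan}. This states that $\HH^i(\bar B,\cE)\to\HH^i(B,\cE)$ is bijective for $i<c-1$ and injective for $i=c-1$, where $c$ is the codimension of the boundary in the minimal compactification. Here $c=g$.
\end{proof}

\subsection{Hodge modules}\label{S:mhm}
Let $Z\subset B$ be a reduced divisor with complement $U$. We recall some facts from Saito's theory \cite{saito}; see also \cite{mp}. Filtrations are written decreasingly.

The $\mathcal D$-module $\cO_B(*Z)$ is holonomic, and its Hodge filtration is a good filtration with $F^1=0$ and $1\in F^0$. The direct image of $\V|_U$ to $B$ is a mixed Hodge module whose underlying filtered $\mathcal D$-module is $\cO_B(*Z)\otimes\cV$. If $\pi:(B',Z')\to(B,Z)$ is a log resolution that is an isomorphism over $U$, then
\begin{equation}\label{eq:log}
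\gr^p_F\DR(\cO_B(*Z)\otimes\cV)\simeq R\pi_*\gr_F^p\bigl(\Omega^\bullet_{B'}(\log Z')\otimes\pi^*\cV\bigr).
\end{equation}
The same holds with $\cO_B$ in place of $\cV$. Now $\gr_F^n\HH^{2n}(U,\V_\C)$ is computed by the logarithmic de Rham complex on a compactification of $B'$ lying over $\bar B$. Restriction to $B'$ therefore gives a commutative square
\begin{equation}\label{eq:square}
\begin{CD}
\gr_F^n\HH^{2n}(B,\V_\C) @>>> \gr_F^n\HH^{2n}(U,\V_\C)\\
@VVV @VVV\\
\HH^n(B,\cE) @>>> \mathbb H^{2n}\bigl(B,\gr^n_F\DR(\cO_B(*Z)\otimes\cV)\bigr).
\end{CD}
\end{equation}

Let $S=\Sym T_B$, graded so that $T_B$ has degree $-1$. For a graded $S$-module $M$, write
$$K(M)=[M\to\Omega_B^1\otimes M\to\dots\to\Omega_B^\delta\otimes M]$$
for its Koszul complex, graded so that $\Omega^1_B$ has degree $1$. Then $\gr_F\DR(\mathcal M)=K(\gr_F\mathcal M)$ for every filtered $\mathcal D$-module $\mathcal M$. Put
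$$\cG:=\gr_F\bigl(\cO_B(*Z)/\cO_B\bigr).$$
This is a coherent $S$-module with the following properties, in which ``degree'' refers to the grading just defined.
\begin{enumerate}[(G1)]
\item $\cG$ is concentrated in degrees $\leq0$.
\item $K(\cG)$ is acyclic in degrees $\leq0$. This follows from \eqref{eq:log} for $\cO_B$, since $R\pi_*\cO_{B'}=\cO_B$.
\item The support of $\cG$ is a conic Lagrangian subvariety $\Lambda\subset T^*B$ lying over $Z$.
\end{enumerate}

\section{Cohomology at the generic point}

In this section we prove Theorem \ref{T:2}. We keep the notation of \S\ref{S:mhm}. Let $\mathcal R\subset T^*B$ be the cone of covectors of rank at most $4$, and define the closed subset
$$Y_Z:=\{x\in B:\ \Lambda_x\cap\mathcal R_x\text{ contains a non-zero covector}\}\subseteq Z.$$

\subsection{Removing a divisor}

\begin{prop}\label{P:gap}
The map $\gr^n_F\DR(\cV)\to\gr_F^n\DR(\cO_B(*Z)\otimes\cV)$ is a quasi-isomorphism over $B\smallsetminus Y_Z$.
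\end{prop}

The statement is local, so we work on an affine open subset of $B\smallsetminus Y_Z$ on which $E$ is trivialized. There $S=\cO\otimes S_0$, where $S_0=\C[t_{ij}]$ is the polynomial ring in the entries of a symmetric $g\times g$ matrix. Moreover $\gr_F\cV=\cO\otimes V_\C$, where the $t_{ij}$ act on $V_\C$ through the nilpotent radical of a Siegel parabolic sub-algebra.

\begin{lem}\label{L:res}
The minimal graded free resolution $F$ of the $S_0$-module $V_\C$ sits in an exact sequence $0\to F'\to F\to F''\to0$ of bounded complexes of finitely generated free modules, such that
\begin{enumerate}[\rm(a)]
\item $F'$ is generated in degrees $\geq n-\delta$, and $F''$ is generated in degrees $<-\delta$;
\item $F'$ is exact outside the locus of matrices of rank at most $4$.
\end{enumerate}
\end{lem}
\begin{proof}
The groups $\mathrm{Tor}^{S_0}(V_\C,\C)$ are the cohomology groups of $K(V_\C)$, with degrees lowered by $\delta$. By \eqref{eq:bgg}, the generators of $F$ thus have degrees $p(I)-\delta$. Let $F'$ be spanned by those with $p(I)\geq n$. It is a sub-complex because $S_0$ lives in non-positive degrees. Then (a) is \eqref{eq:gap}.

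The representation $V$ is contained in $\Sym^k\Q^{2g}\otimes\Sym^k\Q^{2g}$. View the latter as a space of polynomials in variables $x_i,y_i,x_i',y_i'$, $1\leq i\leq g$. Up to a common scalar, $t_{ij}$ acts as
$$y_i\partial_{x_j}+y_j\partial_{x_i}+y'_i\partial_{x'_j}+y'_j\partial_{x'_i}.$$
This matrix is a sum of four rank-one matrices with commuting entries. Hence every $5\times5$ minor $\Delta$ of $(t_{ij})$ annihilates $V_\C$. Multiplication by $\Delta$ on $F$ is therefore of the form $dh+hd$, with $h$ an $S_0$-linear map of degree $-5$. The map $h$ sends a generator of $F'$ to an element of degree at least $n-5-\delta>-\delta$, and $F''$ is zero in these degrees. So $h(F')\subseteq F'$, and $\Delta$ is null-homotopic on $F'$. This proves (b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:gap}]
For a bounded complex $M$ of graded $S$-modules that are flat over $\cO$, put
$$\Phi(M)=K(\cG\otimes_\cO M),$$
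where a vector field $t$ acts on the tensor product as $t\otimes1+1\otimes t$. The functor $\Phi$ preserves short exact sequences and quasi-isomorphisms, and $S$ acts on $\Phi(M)$ through $M$. The cone of the map in the proposition is the degree-$n$ part of $\Phi(\gr_F\cV)$. Extend scalars from $S_0$ to $S$ in Lemma \ref{L:res}. It is enough to show that $\Phi(F')$ and $\Phi(F'')$ are acyclic in degree $n$.

The complex $\Phi(S)$ is, up to a twist and a shift, the standard Koszul resolution of $\cG^-$, where $\cG^-$ denotes $\cG$ with each $t$ acting as $-t$. Thus, for a bounded complex $M$ of free $S$-modules,
\begin{equation}\label{eq:free}
\Phi(M)\simeq\Omega_B^\delta\otimes(\cG^-\otimes_SM)[-\delta].
\end{equation}
By (G1) and Lemma \ref{L:res}(a), the cohomology of $\Phi(F'')$ lies in negative degrees.

By \eqref{eq:free} and Lemma \ref{L:res}(b), the cohomology modules of $\Phi(F')$ are supported on $\Lambda\cap\mathcal R$, hence on the zero section. They are therefore torsion for the ideal $\mathfrak m=(t_{ij})$. Let $C$ be the extended \v Cech complex of $S$ on the $t_{ij}$, $i\leq j$, so that $-\otimes_SC$ computes local cohomology along $\mathfrak m$. It is quasi-isomorphic to $J[-\delta]$, where $J=\HH^\delta_{\mathfrak m}(S)$ is free over $\cO$ and concentrated in degrees $\geq\delta$. We obtain
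$$\Phi(F')\simeq\Phi(F')\otimes_SC=\Phi(F'\otimes_SC)\simeq\Phi(F'\otimes_SJ)[-\delta].$$
Each term $M$ of $F'\otimes_SJ$ is concentrated in degrees $\geq n$. It is the increasing union of its sub-modules $M_{\leq a}$, and $M_{\leq a}/M_{\leq a-1}$ is a free $\cO$-module of degree $a\geq n$ killed by $\mathfrak m$. By (G2), $\Phi$ takes each of these quotients to a complex that is acyclic in degrees $\leq n$. The same then holds for $\Phi(M)$, and hence for $\Phi(F')$.
\end{proof}

\subsection{Conormal vectors of small rank}

\begin{lem}\label{L:special}
A proper special subvariety of $B$ of codimension at most $n$ is a product locus.
\end{lem}
\begin{proof}
Let $G$ be the complexification of its generic Hodge group, a connected reductive group, and let $\mathfrak g\subsetneq\mathfrak{sp}_{2g}(\C)=\Sym^2\C^{2g}$ be its Lie algebra. The tangent space to the subvariety at a general point is $\mathfrak g^{-1,1}\subset\mathfrak{sp}_{2g}^{-1,1}\cong\Sym^2\C^g$. It has codimension at most $g-1$, and the cone of squares has dimension $g$. So $\mathfrak g$ contains a non-zero square $v^2$.

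Choose an irreducible $G$-summand $H\subseteq\C^{2g}$ on which $v^2$ acts non-trivially. Then $v\in H$, and the symplectic form is non-zero, hence non-degenerate, on $H$. Let $\Sigma$ be the closure of $\C^*Gv$. It is irreducible, it spans $H$, and $u^2\in\mathfrak g$ for all $u\in\Sigma$. Two general vectors $u,u'\in\Sigma$ are not orthogonal. Applying the transvections $\exp(tu^2)\in G$ to $u'$, we find $u'+\C u\subseteq\Sigma$. So $\Sigma$ is linear and equal to $H$. Therefore
$$\mathfrak{sp}(H)\subseteq\mathfrak g\subseteq\mathfrak{sp}(H)\oplus\mathfrak{sp}(H^\perp),$$
and in particular $\dim H=2a$ with $0<a<g$.

The decomposition $H\oplus H^\perp$ is compatible with the Hodge decomposition, so the codimension of our subvariety is at least $a(g-a)\geq g-1$. Equality must hold. Thus $a\in\{1,g-1\}$, and $\mathfrak g^{-1,1}$ is the whole $(-1,1)$-part of $\mathfrak{sp}(H)\oplus\mathfrak{sp}(H^\perp)$. The same holds for $\mathfrak g^{1,-1}$, which has the same dimension. These two parts generate, so $\mathfrak g=\mathfrak{sp}_2\oplus\mathfrak{sp}_{2g-2}$. Its unique two-dimensional summand in $\C^{2g}$ is defined over $\Q$, and the lemma follows.
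\end{proof}

We use the Ax--Schanuel theorem in the following form.

\begin{thm}[{Mok--Pila--Tsimerman \cite[Thm.~1.1]{mpt}}]\label{T:AS}
Let $Y\subset B$ be an irreducible subvariety with preimage $\tilde Y\subset\fH_g$, and let $L$ be an affine-linear subspace of codimension $c$ in the space of complex symmetric matrices. If an irreducible component of $L\cap\tilde Y$ has dimension greater than $\dim Y-c$, then its image lies in a proper weakly special subvariety of $B$.
\end{thm}

Since the adjoint group of $\Sp_{2g}$ is simple, a proper weakly special subvariety of $B$ of positive dimension lies in a proper special subvariety.

\begin{prop}\label{P:conormal}
Every irreducible component $Y$ of $Y_Z$ of codimension at most $n$ in $B$ is a product locus.
\end{prop}
\begin{proof}
Some component of $\Lambda\cap\mathcal R$ not contained in the zero section dominates $Y$. By generic smoothness, there is a small open subset $Y_0$ of the smooth locus of $\tilde Y$, and a holomorphic section $\xi$ of $\Lambda$ over $Y_0$ of constant rank $s$, with $1\leq s\leq4$. The Liouville form vanishes on every subvariety of a conic Lagrangian variety \cite[\S1.3]{cg}. Hence
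$$\tr(\xi\,d\tau)=0\quad\text{on }Y_0 .$$
After shrinking $Y_0$, write $\xi=u\,{}^tu$, where $u$ is a holomorphic $g\times s$ matrix of rank $s$. Let $\sigma:Y_0\to\mathrm{Gr}(s,2g)$ send $\tau$ to the column span of $\binom{\tau u}{u}$.

We bound the rank of $\sigma$. Let $\mathrm{GO}_s$ be the group of orthogonal similitudes, and consider the map
$$Y_0\times\mathrm{GO}_s\longrightarrow\C^{2gs},\qquad(\tau,a)\longmapsto(y,x)=(\tau ua,\,ua).$$
It pulls back the form $\tr({}^tx\,dy-{}^ty\,dx)$ to $\tr({}^tx\,d\tau\,x)$. The latter is a multiple of $\tr(\xi\,d\tau)$, so it vanishes. The image of the differential is thus isotropic for a symplectic form, and has dimension at most $gs$. The $1+\binom s2$ directions along $\mathrm{GO}_s$ inject into this image and do not change the column span. Therefore
$$\operatorname{rank}\sigma\leq c-1,\qquad\text{where } c:=gs-\tbinom s2\leq4g-6.$$
We shrink $Y_0$ so that $\sigma$ has constant rank.

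Let $\tau_0\in Y_0$. The fiber of $\sigma$ through $\tau_0$ is contained in
$$L=\{\tau:(\tau-\tau_0)u(\tau_0)=0\},$$
which is affine-linear of codimension $c$. That fiber has dimension at least
$$\dim Y-c+1\geq\delta-5g+8\geq1,$$
the last inequality because $g\geq7$. By Theorem \ref{T:AS}, the image of $\tau_0$ lies in a proper special subvariety. There are only countably many of those, so one of them contains $Y$. We conclude by Lemma \ref{L:special}.
\end{proof}

\subsection{Classes supported on product loci}

\begin{prop}\label{P:product}
Let $Y\subset B$ be a finite union of product loci, stable under $\Sym_g(\Z)$. If $T$ satisfies \eqref{eq:star}, then the local cohomology group $\HH^n_Y(B,\cE)$ contains no non-zero $\chi_T$-eigenvector.
\end{prop}
\begin{proof}
The sheaves $\mathcal H^i_Y(\cE)$ vanish for $i<n$. So an element $\sigma\in\HH^n_Y(B,\cE)$ is a global section of $\mathcal H^n_Y(\cE)$, and comes from $\mathcal{E}xt^n(\cO/\mathcal I_Y^a,\cE)$ for some $a$. By depth, $\mathcal H^n_Y(\cE)$ has no non-zero section supported in codimension greater than $n$. It therefore suffices to show that an eigenvector vanishes at the general point of each component $\fH_P$ of the preimage of $Y$.

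If $P\neq P'$, then $\fH_P\cap\fH_{P'}$ is empty or lies in a copy of $\fH_2\times\fH_{g-2}$. It thus has codimension at least $g-3\geq2$ in $\fH_P$. Let $G_P=\Sp(P^\perp)(\Q)$, acting trivially on $P$. Let $\mathcal S$ be the space of holomorphic sections of $\mathcal{E}xt^n(\cO/\mathcal I_{\fH_P}^a,\cE)$ that are defined outside an analytic subset of codimension $\geq2$ of $\fH_P$ and are fixed by some congruence subgroup of $G_P$. Then $\sigma$ defines an element $\sigma_P\in\mathcal S$. We claim that $G_P$ acts trivially on $\mathcal S$.

On $\fH_P$ we have $E=E_1\oplus E'$, with $E'$ of rank $g-1$, and the normal bundle is $\mathcal N=(E_1\otimes E')^\vee$. Our $\mathcal{E}xt$ sheaf has a finite $G_P$-equivariant filtration with quotients
$$\cE|_{\fH_P}\otimes\det\mathcal N\otimes\Sym^b\mathcal N,\qquad0\leq b<a.$$
By the branching rule from $\mathrm{GL}_g$ to $\mathrm{GL}_{g-1}$, every constituent $E_1^{c}\otimes E'_\nu$ of $\cE|_{\fH_P}$ has $\nu_{g-1}\leq1$. Hence, by Pieri's rule, every constituent of the quotients above has $\nu_{g-1}\leq0$.

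Take a section of such a constituent that is defined outside codimension $2$ and fixed by a congruence subgroup of $G_P$. It extends to $\fH_P$ by Hartogs' theorem, and its restriction to each $\{\tau_1\}\times\fH_{g-1}$ is a Siegel modular form of weight $\nu$. By Freitag's vanishing theorem \cite{freitag}, a non-zero Siegel modular form whose weight has last entry $\leq0$ has weight $\nu=0$ and is constant. (The case of a congruence subgroup reduces to that of the full modular group, by taking the Cartan product of the translates of the form.) So $G_P$ acts trivially on the graded pieces of a finite filtration of $\mathcal S$. Since $G_P$ is perfect, the claim follows.

Finally, regard $\Q^g$ as the Lagrangian subspace of $\Q^{2g}$ fixed by the translations. Since $P^\perp$ has codimension $2$, it contains a primitive vector $u\in\Z^4\oplus0$. The translation by $u\,{}^tu$ is a transvection along $u$, so it belongs to $G_P$ and fixes $\sigma_P$. If $\sigma$ is a $\chi_T$-eigenvector, this translation also multiplies $\sigma_P$ by $e^{2\pi i\,{}^tuTu}\neq1$. Hence $\sigma_P=0$.
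\end{proof}

\begin{proof}[Proof of Theorem \ref{T:2}]
Let $\gamma\in W_{2n}\HH^{2n}(B,\V_\C)$ be a $\chi_T$-eigenvector that vanishes on a non-empty open subset $U$. We may assume that the complement $Z$ of $U$ is a divisor. By \eqref{eq:square} and Proposition \ref{P:gap}, the class $r(\gamma)\in\HH^n(B,\cE)$ vanishes on $B\smallsetminus Y_Z$.

By Proposition \ref{P:conormal}, $Y_Z\subseteq Y\cup Y'$, where $Y'$ is closed of codimension greater than $n$, and $Y$ is a finite union of product loci. We may take $Y$ stable under $\Sym_g(\Z)$, which acts on $B$ through a finite quotient. Since $\HH^n_{Y'\smallsetminus Y}(B\smallsetminus Y,\cE)=0$, the class $r(\gamma)$ vanishes on $B\smallsetminus Y$. It therefore lifts to $\HH^n_Y(B,\cE)$. By averaging, the lift can be chosen to be a $\chi_T$-eigenvector. Proposition \ref{P:product} gives $r(\gamma)=0$, and Lemma \ref{L:hodge} gives $\gamma=0$.
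\end{proof}

\section{Theta series}\label{S:theta}

We now construct classes to which Theorem \ref{T:2} applies. Let $D$ be a quaternion division algebra over $\Q$ that is split over $\R$, and let $p$ be a prime at which it ramifies. Fix a basis $w_1,\dots,w_4$ of $D$, spanning a lattice $L$. The reduced norm is anisotropic over $\Q_p$, so its $p$-adic valuation is bounded on $L\smallsetminus pL$. For every sufficiently large $j$, the quadratic form $q=p^{-j}\mathrm{Nrd}$ thus takes no integral value on a primitive vector of $L$.

For $x=(x_1,\dots,x_g)\in D_\R^g$, let $Q(x)$ be the symmetric matrix such that ${}^tuQ(x)u=q(\sum u_ix_i)$. We put
$$x^0=(w_1,\dots,w_4,0,\dots,0),\qquad T=Q(x^0).$$
Then $T$ satisfies \eqref{eq:star}.

\begin{thm}\label{T:exist}
For some $N\geq3$, the space $W_{2n}\HH^{2n}(B,\V_\C)$ contains a non-zero $\chi_T$-eigenvector.
\end{thm}

\subsection{Square-integrable classes}

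\begin{lem}\label{L:L2}
The natural map from $L^2$-cohomology $\HH^{2n}_{(2)}(B,\V_\C)$ to $\HH^{2n}(B,\V_\C)$ is injective, and its image lies in $W_{2n}$.
\end{lem}
\begin{proof}
By the theorem of Looijenga \cite{looijenga} and Saper--Stern \cite{ss}, this is the restriction map from the intersection cohomology of the minimal compactification $B^*$. The latter is pure \cite{saito}, which gives the second assertion. For the first, it suffices to show that $\mathbb H^{2n}(\Sigma,i^!\mathrm{IC})=0$ for each boundary stratum $i:\Sigma\to B^*$. Here $\mathrm{IC}$ is the intersection complex, normalized to restrict to $\V$ on $B$.

We have $\mathcal H^b(i^!\mathrm{IC})=0$ for $b\leq\operatorname{codim}\Sigma$. The strata of genus at most $g-2$ have codimension at least $2g-1$, and so do not contribute.

Let $\Sigma$ have genus $g-1$, hence codimension $g$. For $b>g$, the sheaf $\mathcal H^b(i^!\mathrm{IC})$ is the restriction to $\Sigma$ of the $(b-1)$-th direct image of $\V$ under $B\to B^*$. This is the local system attached to the representation $\HH^{b-1}(\mathfrak u,V)$ of $\Sp_{2g-2}$, where $\mathfrak u$ is the nilpotent radical of the stabilizer of a line. By Kostant's theorem, the infinitesimal character of each constituent is obtained by deleting one entry of $\lambda+\rho$. It contains $k+g$ or $k+g-1$, so no constituent is trivial.

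Borel's vanishing theorem, in the form \cite[Thm.~2]{tshishiku}, states that for $h\geq3$ a finite-index subgroup of $\Sp_{2h}(\Z)$ has no cohomology in degrees less than $h$ with coefficients in a non-trivial irreducible algebraic representation. We apply it with $h=g-1$. As $2n-b\leq g-3$, we get $\HH^{2n-b}(\Sigma,\mathcal H^b(i^!\mathrm{IC}))=0$.
\end{proof}

\subsection{The theta lift}\label{S:lift}
Put $m=k+g$. After scaling, we identify $(D_\R,q)$ with the space of matrices
$$x=\begin{pmatrix}z_+&z_-\\ \bar z_-&\bar z_+\end{pmatrix},\qquad q(x)=|z_+|^2-|z_-|^2 .$$
The identity component of its orthogonal group is $H=(\mathrm{SU}(1,1)\times\mathrm{SU}(1,1))/\pm1$, acting by $x\mapsto h_1xh_2^{-1}$.

Choose $M\geq3$ such that $MT$ is integral, and let $\Gamma'$ be the group of isometries of $L$ that are trivial modulo $M$. Its elements have determinant $1$. The spinor norm takes finitely many values on the finitely generated group $\mathrm{SO}(L)$, and each non-trivial value is a non-square at some prime. So if $M$ is sufficiently divisible, the spinor norm is trivial on $\Gamma'$, and $\Gamma'\subset H$.

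The quotient $\Gamma'\backslash H$ is compact because $q$ is anisotropic. Since $\Gamma'$ is neat, its first projection is a torsion-free cocompact arithmetic subgroup of $\mathrm{PSU}(1,1)$. This subgroup uniformizes a compact curve of genus at least $2$, whose $m$-canonical system has no base point. It therefore fixes a holomorphic $m$-differential $\eta(w)\,dw^m$ on the unit disc with $\eta(0)=1$. We define a bounded function on $\Gamma'\backslash H$ by
$$\phi(h)=\eta(h_1\cdot0)\,h_1'(0)^m ,$$
where $h_1'$ is the derivative of the M\"obius transformation $h_1$.

Let $\omega$ be the Weil representation of $\Sp_{2g}(\R)$ on the Schwartz space of $D_\R^g$. It commutes with $H$. The unipotent and Levi elements of the Siegel parabolic subgroup act by
$$\omega(\mathbf n(b))\varphi(x)=e^{2\pi i\tr(bQ(x))}\varphi(x),\qquad\omega(\mathbf m(a))\varphi(x)=(\det a)^2\varphi(xa).$$
With $\varphi_0=e^{-2\pi(|z_+|^2+|z_-|^2)}$, we take
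$$\varphi(x)=z_+(x_1)^m\,z_-(x_2)^m\prod_{i=1}^g\varphi_0(x_i),$$
and for $y\in\Sp_{2g}(\R)$ we set
$$\Theta(y)=\int_{\Gamma'\backslash H}\ \sum_{x\in x^0+ML^g}\bigl(\omega(y)\varphi\bigr)(h^{-1}x)\ \phi(h)\,dh .$$
By the transformation law for theta series, $\Theta$ is left-invariant under $\Gamma(N)$ for some $N\geq3$. Since $Q(x)-T$ is integral for every $x$ in the sum,
\begin{equation}\label{eq:eigen}
\Theta(\mathbf n(b)y)=\chi_T(b)\,\Theta(y)\quad\text{for all }b\in\Sym_g(\Z).
\end{equation}

We need two standard properties of the dual pair $(\Sp_{2g},\mathrm O(2,2))$.
\begin{enumerate}[(W1)]
\item In the Fock model, $\mathrm U(g)$ acts on $\Sym\bigl((\C^g)^{\oplus2}\oplus(\C^{g\vee})^{\oplus2}\bigr)$, with no twist by the determinant \cite{howe2}. The function $\varphi$ corresponds to a multiple of $e_1^m\otimes(e_2^\vee)^m$ in a copy of $\Sym^m\C^g\otimes\Sym^m\C^{g\vee}$. So it generates the irreducible representation of $\mathrm U(g)$ of highest weight $(m,0,\dots,0,-m)$.
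\item The centers of the two enveloping algebras act compatibly in $\omega$: the infinitesimal character $(a,b)$ of $\mathrm O(2,2)$ corresponds to the infinitesimal character $(a,b,g-2,\dots,1)$ of $\Sp_{2g}$ \cite{przebinda}. We only use the resulting identity between Casimir operators.
\end{enumerate}
The function $\phi$ is a holomorphic form of weight $2m$ on the first factor of $H$ and is constant on the second. Its infinitesimal character is therefore $(m,m-1)$. Since $(m,m-1,g-2,\dots,1)=\lambda+\rho$, the Casimir operator of $\Sp_{2g}$ has the same eigenvalue on $\Theta$ as on $V$.

\begin{lem}\label{L:square}
The function $\Theta$ is square-integrable on $\Gamma(N)\backslash\Sp_{2g}(\R)$.
\end{lem}
\begin{proof}
Use coordinates $t_1\gg\dots\gg t_g\gg1$ on the torus part of a Siegel set. On that set, the theta series and each of its finitely many translates under $\Sp_{2g}(\Z)$ are $O\bigl((t_1\cdots t_g)^2\bigr)$, uniformly for $h$ in a compact set. Indeed, the sum of the absolute values of a Schwartz function over a lattice stays bounded when the lattice is dilated by such $t_i$.

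The invariant measure is $\prod_it_i^{-2(g+1-i)}\,d^\times t_i$. So it suffices that all the sums $\sum_{i\leq s}\bigl(4-2(g+1-i)\bigr)=s(s+3-2g)$, $1\leq s\leq g$, be negative. This holds for $g\geq4$.
\end{proof}

\begin{lem}\label{L:nonzero}
The function $\Theta$ is not zero.
\end{lem}
\begin{proof}
Let $x\in x^0+ML^g$ satisfy $Q(x)=T$. Then $(x_1,\dots,x_4)$ is the image of $(w_1,\dots,w_4)$ under a unique element of $\Gamma'$. The other $x_i$ are orthogonal to this basis, so they vanish. Let $\psi$ be the restriction of $\varphi$ to $D_\R^4$. By unfolding, the $T$-th Fourier coefficient of $\Theta$ at $\mathbf m(a)$, for $a\in\mathrm{GL}_4(\R)\subset\mathrm{GL}_g(\R)$, is $(\det a)^2\,\Psi((w_1,\dots,w_4)a)$, where
$$\Psi(x)=\int_H\psi(h^{-1}x)\,\phi(h)\,dh .$$
If $\Theta=0$, then $\Psi$ vanishes on all bases of $D_\R$. We contradict this by showing that
\begin{equation}\label{eq:pos}
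\int_{D_\R^4}\Psi\,\bar\psi=\int_Hc(h)\,\phi(h)\,dh>0,\qquad\text{where } c(h)=\int_{D_\R^4}\psi(h^{-1}x)\overline{\psi(x)}\,dx .
\end{equation}

Use the Cartan decomposition $h=\kappa a\kappa'$. Here $\kappa,\kappa'$ lie in the diagonal torus of $H$, and $a=a(s,t)$ acts by a hyperbolic rotation of parameter $s$ on $(\mathrm{Re}\,z_+,\mathrm{Re}\,z_-)$ and of parameter $t$ on $(\mathrm{Im}\,z_+,\mathrm{Im}\,z_-)$. The Haar measure has density $|\sinh(s+t)\sinh(s-t)|$. Bounding $|\psi|$ by a Gaussian gives
$$\int|\psi(h^{-1}x)\psi(x)|\,dx=O\bigl((\cosh s\cosh t)^{-4}\bigr).$$
Hence the double integral converges absolutely, and the equality in \eqref{eq:pos} holds.

We have $\psi(\kappa x)=\epsilon(\kappa)\psi(x)$, where $\epsilon(\kappa)=\kappa_1'(0)^m$. Therefore
$$c(\kappa a\kappa')\,\phi(\kappa a\kappa')=c(a)\,a_1'(0)^m\,\eta(\kappa_1a_1\cdot0).$$
Here $a_1'(0)>0$, and the average of the last factor over $\kappa_1$ is $\eta(0)=1$. It remains to see that $c(a)>0$.

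Now $c(a)$ is a product of four integrals over $D_\R$. In each we substitute $x\mapsto a^{1/2}x$. The measure $\varphi_0(a^{-1/2}x)\varphi_0(a^{1/2}x)\,dx$ is a positive multiple of a centered Gaussian law. Under it the four real coordinates are independent, with variance $(8\pi\cosh s)^{-1}$ for the real parts and $(8\pi\cosh t)^{-1}$ for the imaginary parts. For either sign, put $u=z_\pm(a^{-1/2}x)$ and $u'=\overline{z_\pm(a^{1/2}x)}$. Then
$$\mathbf E[u^2]=\mathbf E[u'^2]=0,\qquad\mathbf E[uu']=\frac1{8\pi}\Bigl(\frac1{\cosh s}+\frac1{\cosh t}\Bigr).$$
By Wick's formula, $\mathbf E[u^mu'^m]=m!\,\mathbf E[uu']^m>0$. So the first two integrals are positive. The other two are integrals of Gaussians.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:exist}]
Let $\mathfrak{sp}_{2g}(\C)=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition. Consider the $2n$ non-compact roots
$$\varepsilon_1+\varepsilon_i\quad(1\leq i<g),\qquad-\varepsilon_g-\varepsilon_i\quad(1<i\leq g).$$
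They are exactly those that are positive on $(1,0,\dots,0,-1)$. So the wedge product of their root vectors is a highest weight vector for $\mathfrak k$, of weight $g(\varepsilon_1-\varepsilon_g)$. The extremal vector of $V_\C$ of weight $k(\varepsilon_1-\varepsilon_g)$ is also a highest weight vector for $\mathfrak k$. Hence $\bigwedge^{2n}\mathfrak p\otimes V_\C$ contains the self-dual representation of $\mathrm U(g)$ of highest weight $(m,0,\dots,0,-m)$.

By (W1) and Lemma \ref{L:nonzero}, the right $\mathrm U(g)$-translates of $\Theta$ span a copy of that representation. We obtain a non-zero element of
$$\Bigl(C^\infty\bigl(\Gamma(N)\backslash\Sp_{2g}(\R)\bigr)\otimes{\textstyle\bigwedge^{2n}}\mathfrak p^\vee\otimes V_\C\Bigr)^{\mathrm U(g)},$$
that is, a non-zero $\V_\C$-valued $2n$-form on $B$. It is square-integrable by Lemma \ref{L:square}. By Kuga's formula \cite[Ch.~II, \S2]{bw}, the Laplacian is the difference of the two Casimir operators, so the form is harmonic. As the metric is complete, it defines a non-zero class in $\HH^{2n}_{(2)}(B,\V_\C)$. This class is a $\chi_T$-eigenvector by \eqref{eq:eigen}. We conclude by Lemma \ref{L:L2}.
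\end{proof}

\section{Applications}\label{S:app}

\subsection{Hodge classes on powers of the universal abelian variety}
For a torsion-free congruence subgroup $\Gamma\subset\Sp_{2g}(\Q)$, put $B_\Gamma=\Gamma\backslash\fH_g$. Let $\mathrm{Hdg}_\Gamma$ be the image of
$$W_{2n}\HH^{2n}(B_\Gamma,\V)\longrightarrow\varinjlim_U\HH^{2n}(U,\V),$$
where $U$ runs through the non-empty Zariski open subsets of $B_\Gamma$. For $\Gamma_1\subset\Gamma$, the pull-back $\mathrm{Hdg}_\Gamma\to\mathrm{Hdg}_{\Gamma_1}$ is injective, as one sees by taking traces.

\begin{prop}\label{P:inf}
The $\Q$-vector space $\varinjlim_\Gamma\mathrm{Hdg}_\Gamma$ is infinite-dimensional.
\end{prop}
\begin{proof}
By Theorems \ref{T:2} and \ref{T:exist}, its complexification contains a non-zero $\chi_T$-eigenvector for each matrix $T$ of Section \ref{S:theta}. As $j$ varies, these characters are infinitely many.
\end{proof}

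\begin{proof}[Proof of Theorem \ref{T:1}]
Each component $B$ of $\mathcal A_{g,d,N}$ is of the form $B_\Gamma$, where $\Gamma$ is the level-$N$ subgroup of the stabilizer of one of finitely many lattices in $\Q^{2g}$. For $N$ sufficiently divisible, $\Gamma$ is contained in a principal congruence subgroup $\Gamma(N_0)$ with $\mathrm{Hdg}_{\Gamma(N_0)}\neq0$. Pulling back, we obtain a rational class $\gamma\in W_{2n}\HH^{2n}(B,\V)$ that vanishes on no non-empty open subset. By Lemma \ref{L:hodge} it has type $(n,n)$.

Multiplication by $2$ on $\cX^k$ acts on $R^bf^k_*\Q$ as $2^b$. Its eigenspaces give a decomposition of mixed Hodge structures
$$\HH^s(\cX^k,\Q)=\bigoplus_{a+b=s}\HH^a(B,R^bf^k_*\Q),$$
which splits the Leray filtration and is compatible with restriction over open subsets of $B$. Through $\V(-k)\subset R^{2k}f^k_*\Q$, we view $\gamma$ as a Hodge class in $W_{2k+2n}\HH^{2k+2n}(\cX^k,\Q)$.

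This Hodge structure is the image of the cohomology of any smooth projective compactification. By semi-simplicity of polarizable Hodge structures, $\gamma$ lifts to a Hodge class $\alpha$ there. Property (i) holds because $2n>0$, and (ii) holds by the choice of $\gamma$.
\end{proof}

\subsection{Generically defined cycles}
We recall O'Sullivan's theorem \cite{osullivan}. The symmetrically distinguished cycles on an abelian variety form a sub-algebra of the Chow ring that contains the symmetric divisors and injects into cohomology. They are stable under pull-back and push-forward along homomorphisms, hence under composition of correspondences. The Chow--K\"unneth projectors are symmetrically distinguished \cite[Lemma~2.6]{vial}.

\begin{proof}[Proof of Theorem \ref{T:3}]
We take for $\alpha$ the class just constructed. Let $A$ be a very general fiber of $\cX\to B$. By the invariant theory of $\Sp_{2g}$, an equivariant projector of $\HH^*(A^k,\Q)$ onto the chosen summand $V\subset\HH^{2k}(A^k,\Q)$ is the class of a polynomial $\pi$ in the polarization and Poincar\'e classes. This polynomial defines a relative self-correspondence of $\cX^k$ over $B$.

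The action of $\pi$ respects the Leray filtration. So the class of $\pi_*z$ lies in the $2n$-th step of that filtration, and has image $\gamma$ in $\HH^{2n}(B,R^{2k}f_*^k\Q)$. It therefore vanishes over no non-empty open subset of $B$. By spreading out \cite[\S3.1]{voisin}, we get $\pi_*(z|_{A^k})\neq0$.

It remains to show that $\pi_*$ kills every product of $k+n$ divisors on $A^k$. Every divisor class is the sum of a symmetric class and an algebraically trivial one. So it is enough to consider a product $\beta\cdot D_1\cdots D_a$, where the $D_i$ are algebraically trivial and $\beta$ is a product of $k+n-a$ symmetric divisors. We have
$$\pi_*(\beta\cdot D_1\cdots D_a)=\Xi_*(D_1\times\dots\times D_a),\qquad\Xi=\pi\circ(\beta\cdot)\circ\Delta^*\circ(\pi^1)^{\otimes a}.$$
Here $\pi^1$ is the first Chow--K\"unneth projector of $A^k$ and $\Delta:A^k\to(A^k)^a$ is the diagonal.

In cohomology, $\Xi$ is an $\Sp_{2g}$-equivariant map $\HH^1(A^k,\Q)^{\otimes a}\to V$. For degree reasons it vanishes unless $a=2n$. It also vanishes when $a=2n$, because $V$ does not occur in a tensor power of the standard representation of order less than $2k$, and $k>n$. Since $\Xi$ is symmetrically distinguished, $\Xi=0$.
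\end{proof}

\begin{proof}[Proof of Corollary \ref{C:1}]
Part (2) is immediate from Theorem \ref{T:3}. For (1), fix an integer $s$. By Proposition \ref{P:inf}, for $N$ sufficiently divisible there are Hodge classes $\alpha_1,\dots,\alpha_s$ as in Theorem \ref{T:1} that remain linearly independent over every non-empty open subset of $B$. Represent them by cycles $z_i$. The restrictions of the $z_i$ to a very general fiber are generically defined and homologically trivial. They are linearly independent, since a relation would spread out over an open subset of $B$. Finally, a non-zero homologically trivial cycle is not symmetrically distinguished.
\end{proof}

\begin{rmk}
Some lower bound on $k$ is to be expected in Theorem \ref{T:1}. On the generic fiber, the motive corresponding to $\V(-k)$ is a summand of $\mathfrak h^1(A)^{\otimes2k}$, hence of the motive of a product of $2k$ curves. It carries no cycle of codimension $k+g-1$ when $k<g-1$. For such $k$, every algebraic class in $\HH^{2g-2}(B,\V)$ vanishes at the generic point of $B$. We do not know whether the assumption $g\geq7$ is necessary.
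\end{rmk}

\end{document}
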